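\documentclass[11pt,journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title{Nonconvex quadratic programming over a polytope:\\ a sublinear factor using row initializations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
How well can one maximize an indefinite quadratic function over a polytope in polynomial time? For a polytope in $\R^d$ with $m$ inequalities, the standard guarantee dates from the early 1990s and recovers an $\Omega(1/d^2)$ fraction of the range of the objective. We give a deterministic algorithm that recovers an $\Omega(k^{-2/3}\log^{-1/3}m)$ fraction, where $k\le d$ bounds the number of positive eigenvalues of the Hessian. No symmetry or conditioning of the polytope is assumed. The algorithm solves the usual semidefinite relaxation, uses every row of the resulting moment matrix as an initialization, and rounds by linear programming. If no row is a good initialization, a suitable sign vector is. The method also improves the guarantee for polynomials of every fixed degree. Finally, we show that a polynomial loss is unavoidable: its exponent is at least $3/8$ under the planted clique conjecture, and at least $1/2$ under the planted sparse vector conjecture.
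\end{abstract}

\section{Introduction}

Let $P=\{x\in\R^d: a_i^\top x\le b_i,\ i=1,\dots,m\}$ be nonempty and bounded, and let $Q$ be a symmetric matrix. How close can an efficient algorithm come to solving
\begin{equation}\label{eq:qp}
\max_x\; f(x)=x^\top Qx+c^\top x\quad\text{s.t.}\quad x\in P\qquad?
\end{equation}
The problem is convex when $Q\preceq0$, and it is NP-hard as soon as $Q$ has one positive eigenvalue~\cite{PV}. Write $f_{\max}$ and $f_{\min}$ for the extreme values of $f$ on $P$, and $\Delta=f_{\max}-f_{\min}$ for its range. We call $\hat x\in P$ a \emph{$\rho$-approximation} if
\[
f(\hat x)-f_{\min}\ \ge\ \Delta/\rho .
\]
This is the customary measure for nonlinear programs~\cite{Vav92,BR}, where it is often expressed as a relative error of $1-1/\rho$. We show that a factor $\rho$ sublinear in $d$ is achievable for every instance with polynomially many constraints.

\subsection{Motivation}
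Problem~\eqref{eq:qp} is the most basic nonconvex extension of linear programming. The following examples all need its full generality in the constraints.

\smallskip\noindent\textbf{Bilinear Programming.} Here one maximizes $x^\top Cy$, with $x$ and $y$ ranging over two polytopes. Each block alone is a linear program, so alternating between the blocks is a classical heuristic~\cite{Konno}. Its outcome depends on the starting point.

\smallskip\noindent\textbf{Containment of Convex Bodies.} For origin-symmetric bodies $K,K'$, the maximum of $x^\top y$ over $K\times K'$ is the least dilation of the polar of $K'$ that contains $K$. When both bodies are projections of polytopes, this is an instance of~\eqref{eq:qp}.

\smallskip\noindent\textbf{Sparse Vectors in a Subspace.} Minimizing $\norm x_1/\norm x_2$ over a subspace is a standard surrogate for finding its sparsest vector~\cite{QSW}. It amounts to maximizing $\norm x_2^2$ over a section of the $\ell^1$ ball.

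\subsection{Prior Arts}
Ye~\cite{Ye92} and Vavasis~\cite{Vav93} obtained $\rho=O(d^2)$ by optimizing $f$ over a large inscribed ellipsoid; see also Fu, Luo and Ye~\cite{FLY}. The ellipsoid may have to be dilated by a factor $d$ to cover $P$, and a quadratic objective squares this loss. We know of no better published guarantee for general polytopes. For polynomials of fixed degree $D$, the ellipsoid-based method of He, Li and Zhang~\cite{HLZ} gives $\rho=O(d^{3D/2-1})$ on a general polytope.

Special feasible sets behave much better. There is a constant factor for boxes~\cite{Ye99} and an approximation scheme for simplices~\cite{BdK}. Nemirovski, Roos and Terlaky~\cite{NRT} obtain $O(\log m)$ for quadratic forms under symmetric constraints $|a_i^\top x|\le1$. On general polytopes, Vavasis~\cite{Vav92} reaches any fixed accuracy in time exponential in the number $k$ of positive eigenvalues.

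A fairer baseline than $d^2$ is $d$. A barycentric spanner~\cite{AK} of $P-P$ consists of $d$ of its points that generate all the others with coefficients in $[-2,2]$. Trying each of them as one argument of the form $h^\top Qh'$, and optimizing the other argument by linear programming, loses only a factor $O(d)$. Black-box methods essentially stop there. Eisenbrand et al.~\cite{ERRS} prove that the containment value above cannot be estimated within $o(d/\log d)$ from polynomially many membership queries, even for symmetric bodies.

For explicit inputs, the known lower bounds are much smaller. Bellare and Rogaway~\cite{BR} exclude a factor $2^{\log^\delta d}$ for some $\delta>0$, unless NP has quasipolynomial algorithms. Bhattiprolu~\cite{Bha} excludes $2^{\log^{1-\eps}d}$ already for the $\ell^1/\ell^2$ problem, under the randomized version of that assumption. This leaves a basic question. \emph{Does access to the inequalities of $P$ allow a factor polynomially smaller than $d$, for every quadratic objective?}

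\begin{table}[t]
\centering
\caption{Polynomial-time approximation of a quadratic function over a general polytope}
\label{tab}
\begin{tabular}{c|c|c}
\hline
Method or assumption & Factor & Status\\ \hline
Inscribed ellipsoid~\cite{Ye92,Vav93,FLY} & $O(d^2)$ & achievable\\
Barycentric spanner~\cite{AK}, used as above & $O(d)$ & achievable\\
This work & $O(k^{2/3}\log^{1/3}m)$, $k\le d$ & achievable\\ \hline
No randomized quasipolynomial algorithm for NP~\cite{Bha} & $2^{\log^{1-\eps}d}$ & excluded\\
Planted clique (this work) & $d^{3/8-\eps}$ & excluded\\
Planted sparse vector (Section~\ref{sec:hard}) & $d^{1/2-\eps}$ & excluded\\ \hline
\end{tabular}
\end{table}

\subsection{Contributions and Recent Developments}
We answer the question affirmatively, with the factor $O(k^{2/3}\log^{1/3}m)$; see Table~\ref{tab}. The same factor bounds the gap of the standard semidefinite relaxation. For degree $D$, we lower the exponent from $3D/2-1$ to $3D/4-5/6$. We do not determine the optimal exponent for~\eqref{eq:qp}. Under the planted sparse vector conjecture it lies between $1/2$ and $2/3$.

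The main idea comes from Qu, Sun and Wright~\cite{QSW}. To find a sparse vector planted in a random subspace, they start an alternating method from every row of a basis matrix and finish with a linear program. Rows in the support are biased towards the target, and the bias grows as the target gets sparser. We apply this idea to the vector of slacks of a worst-case polytope. Nothing forces that vector to be sparse, but its failure to be sparse is exactly what rounding by signs needs.

Playing rows against a second rounding has precedents in unconstrained problems. Barak, Kelner and Steurer~\cite{BKS} do so for analytically sparse vectors, and Hopkins and Tiegel~\cite{HT} recently used rows to improve the approximation of $2\to q$ norms. Our sign rounding is that of~\cite{NRT}, restricted to leading eigenspaces. The feasibility of the rows of a moment matrix goes back to Lov\'asz and Schrijver~\cite{LS}. The new step is to show that a constraint which obstructs sign rounding yields a good initialization, even for an indefinite objective.

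\subsection{Paper Organization and Notations}
Section~\ref{sec:form} sets up the relaxation and Section~\ref{sec:alg} describes the algorithm. Section~\ref{sec:main} states the guarantees and derives the main one from three propositions. Section~\ref{sec:hard} gives the lower bounds, and Section~\ref{sec:disc} discusses what remains open. The appendices contain all remaining proofs.

Inputs are rational. Unmarked norms are Euclidean, and $[m]=\{1,\dots,m\}$. The letters $C,C_1,c_1$ denote positive absolute constants. We set $L=2\ln(2m)$. The \emph{width} of $P$ in direction $u$ is
\[
w(u)=\max_{y,y'\in P}u^\top(y-y').
\]
For a finite set $\mathcal C\subset P$, we write $\osc_{\mathcal C}f=\max_{\mathcal C}f-\min_{\mathcal C}f$.

\section{Problem Formulation and Global Bounds}\label{sec:form}

The affine hull of $P$ can be computed in polynomial time. Restricting to it increases neither the rank of $Q$ nor its number of positive eigenvalues. We therefore assume that $P$ is full-dimensional and that every $a_i$ is nonzero.

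Consider a random point of $P$ with mean $\mu$ and covariance $\Sigma$. Its slacks $s_i(x)=b_i-a_i^\top x$ are nonnegative, and so are their pairwise products. Taking expectations, and writing $\bar s_i=s_i(\mu)$, leads to the relaxation
\begin{equation}\label{eq:sdp}
\begin{aligned}
v^\star=\max_{\mu,\Sigma}\quad & v(\mu,\Sigma)=f(\mu)+\tr(Q\Sigma)\\
\text{s.t.}\quad & \Sigma\succeq0,\qquad \bar s_i\ge0,\qquad
M_{ij}:=\bar s_i\bar s_j+a_i^\top\Sigma a_j\ge0\qquad(i,j\in[m]).
\end{aligned}
\end{equation}
In the variables $\mu$ and $X=\Sigma+\mu\mu^\top$ this is a semidefinite program. It is the well-known SDP--RLT relaxation~\cite{ST,Ans}. We call a feasible pair \emph{interior} if $\Sigma\succ0$ and all $\bar s_i>0$. Interior pairs exist, and by convexity they are dense in the feasible set.

Every pair $(x,0)$ with $x\in P$ is feasible, so $v^\star\ge f_{\max}$. In the other direction we have the following bound.

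\begin{theorem}[Gap of the relaxation]\label{thm:gap}
If $Q$ has at most $k$ positive eigenvalues, then
\[
f_{\max}\ \le\ v^\star\ \le\ f_{\max}+3L^{1/3}k^{2/3}\Delta .
\]
\end{theorem}

The proof is by the rounding algorithm of the next section.

\section{Algorithm based on Row Initialization and LP Rounding}\label{sec:alg}

Fix an interior pair $(\mu,\Sigma)$. In whitened coordinates, the objective and the constraints are described by
\[
S=\Sigma^{1/2}Q\,\Sigma^{1/2},\qquad z_i=\Sigma^{1/2}a_i/\bar s_i .
\]
Thus $\mu+\Sigma^{1/2}\xi\in P$ if and only if $z_i^\top\xi\le1$ for all $i$. Let $\lambda_1\ge\dots\ge\lambda_r>0$ be the positive eigenvalues of $S$. By Sylvester's law of inertia, $r\le k$. For $j\in[r]$, let $V_j\in\R^{d\times j}$ hold orthonormal eigenvectors for $\lambda_1,\dots,\lambda_j$, and put
\[
\alpha_j=\max_{i\in[m]}\norm{V_j^\top z_i}.
\]
The $z_i$ span $\R^d$ because $P$ is bounded, so $\alpha_j>0$.

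\begin{algorithm}[t]
\caption{Rounding the relaxation~\eqref{eq:sdp}}\label{alg}
\begin{algorithmic}[1]
\REQUIRE An interior pair $(\mu,\Sigma)$.
\STATE For each $i\in[m]$, form the row initialization $x^i=\mu-\Sigma a_i/\bar s_i$.
\STATE For each $j\in[r]$, use Lemma~\ref{lem:signs} to find $\sigma\in\{\pm1\}^j$ with $\tau:=\max_i|z_i^\top V_j\sigma|\le\alpha_j\sqrt L$. Form the sign initialization $\tilde x^j=\mu+\Sigma^{1/2}V_j\sigma/\tau$.
\STATE Set $\mathcal C=\{\mu\}$.
\FOR{each of the $m+r$ initializations $x$}
\STATE Find a maximizer $y$ and a minimizer $y'$ over $P$ of the linear function with coefficient vector $Q(x-\mu)$.
\STATE Add the midpoints $\frac{x+y}2,\ \frac{x+y'}2,\ \frac{\mu+y}2,\ \frac{\mu+y'}2$ to $\mathcal C$.
\ENDFOR
\STATE Return the point $\hat x\in\mathcal C$ with the largest value of $f$.
\end{algorithmic}
\end{algorithm}

\smallskip\noindent\textbf{Initialization.} The $i$-th row of $M$, divided by $\bar s_i$, is the slack vector of the point $x^i$ in Algorithm~\ref{alg}. For intuition, suppose that $(\mu,\Sigma)$ comes from a true distribution. Then $x^i$ is the mean after reweighting by $s_i$, and $\norm{z_i}$ is the ratio of the standard deviation of $s_i$ to its mean. For a nonnegative variable, a large ratio means that it is sparse: usually small and occasionally large. In that case the reweighting moves the mean a long way. If instead every ratio is small, then a long step along a sign vector stays inside $P$.

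\smallskip\noindent\textbf{Rounding by linear programming (LP).} A long step need not increase an indefinite objective, because positive and negative curvature can cancel. We therefore use the step $x-\mu$ only as the first argument of the bilinear form $h^\top Qh'$, and we optimize the second argument over $P-P$. This is one half-step of alternating maximization. Its value is the \emph{gain}
\[
g(x)=w\bigl(Q(x-\mu)\bigr).
\]
The four midpoints convert the gain into a value of $f$.

\section{Main Results and Sketch of Analysis}\label{sec:main}

\subsection{Main Results}

\begin{theorem}[Quadratic programming]\label{thm:main}
Suppose that $Q$ has at most $k\ge1$ positive eigenvalues. A deterministic polynomial-time algorithm returns $\hat x\in P$ with
\[
f(\hat x)-f_{\min}\ \ge\ \frac{\Delta}{C\,k^{2/3}L^{1/3}} .
\]
\end{theorem}

The factor does not involve $d$, so auxiliary variables cost nothing beyond the inequalities that they bring. The range itself can be estimated as well.

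\begin{corollary}[Range]\label{cor:range}
If $Q$ has rank at most $k\ge1$, a deterministic polynomial-time algorithm returns $\hat x,\check x\in P$ with $f(\hat x)-f(\check x)\ge\Delta/(Ck^{2/3}L^{1/3})$.
\end{corollary}

For example, let $K,K'\subset\R^k$ be origin-symmetric bodies, given as linear images of polytopes with $m$ inequalities in total. On the product of these polytopes, $x^\top y$ is a quadratic form of rank at most $2k$ whose range is twice its maximum. The containment value is thus approximable within $O(k^{2/3}\log^{1/3}m)$. For polynomial $m$, this is below the oracle bound of~\cite{ERRS}.

\begin{theorem}[Fixed degree]\label{thm:poly}
Fix $D\ge2$. Given $P$ and a polynomial $f$ of degree at most $D$, a randomized polynomial-time algorithm returns, with probability at least $2/3$, a $\rho$-approximation with
\[
\rho=C_D\,d^{\,3D/4-5/6}\,L^{D/4-1/6}.
\]
The constant $C_D$ depends only on $D$.
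\end{theorem}
\begin{proof}See Appendix~\ref{app:poly}.\end{proof}

\subsection{A Sketch of Analysis}
The analysis compares the two kinds of initialization on each leading eigenspace. The first kind improves as $\alpha_j$ grows.

\begin{proposition}[Good row initialization]\label{prop:row}
Every $x^i$ lies in $P$. For each $j\in[r]$ there is an $i$ with $g(x^i)\ge2\lambda_j\alpha_j$.
\end{proposition}
\begin{proof}See Appendix~\ref{app:init}.\end{proof}

The second kind improves as $\alpha_j$ shrinks.

\begin{proposition}[Good sign initialization]\label{prop:sign}
For each $j\in[r]$, the point $\tilde x^j$ lies in $P$ and satisfies $g(\tilde x^j)\ge2j\lambda_j/(L\alpha_j^2)$.
\end{proposition}
\begin{proof}See Appendix~\ref{app:init}.\end{proof}

Whichever gain is larger, the rounding keeps a constant fraction of it.

\begin{proposition}[Success of rounding]\label{prop:round}
We have $\mathcal C\subset P$, and $\osc_{\mathcal C}f\ge g(x)/4$ for every initialization $x$.
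\end{proposition}
\begin{proof}See Appendix~\ref{app:round}.\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:gap} and~\ref{thm:main} and Corollary~\ref{cor:range}]
Let $G$ be the largest gain among the initializations.
\begin{enumerate}
\item \textbf{Eliminating $\alpha_j$.} Multiply the square of the bound in Proposition~\ref{prop:row} by the bound in Proposition~\ref{prop:sign}. For every $j\in[r]$, this gives
\[
G^3\ \ge\ (2\lambda_j\alpha_j)^2\cdot\frac{2j\lambda_j}{L\alpha_j^2}=\frac{8j\lambda_j^3}{L},
\qquad\text{so}\qquad \lambda_j\le\frac G2\Bigl(\frac Lj\Bigr)^{1/3}.
\]

\item \textbf{Summing the spectrum.} Since $\sum_{j\le k}j^{-1/3}\le\frac32k^{2/3}$,
\[
\tr(Q\Sigma)=\tr S\le\sum_{j\le r}\lambda_j\le\tfrac34L^{1/3}k^{2/3}G.
\]
Proposition~\ref{prop:round} now yields
\begin{equation}\label{eq:key}
v(\mu,\Sigma)\ \le\ f(\mu)+3L^{1/3}k^{2/3}\osc_{\mathcal C}f .
\end{equation}

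\item \textbf{The gap.} We have $f(\mu)\le f_{\max}$ and $\osc_{\mathcal C}f\le\Delta$. Taking the supremum over interior pairs proves Theorem~\ref{thm:gap}.

\item \textbf{The output.} Appendix~\ref{app:bits} shows that a polynomial-time implementation, run on a nearly optimal pair, achieves
\begin{equation}\label{eq:keybits}
f_{\max}-\Delta/4\ \le\ f(\mu)+6L^{1/3}k^{2/3}\osc_{\mathcal C}f .
\end{equation}
Both $f(\mu)-f_{\min}$ and $\osc_{\mathcal C}f$ are at most $f(\hat x)-f_{\min}$. Hence
\[
\tfrac34\Delta\le\bigl(1+6L^{1/3}k^{2/3}\bigr)\bigl(f(\hat x)-f_{\min}\bigr),
\]
which proves Theorem~\ref{thm:main}.

\item \textbf{The range.} Run the algorithm on $f$ and on $-f$, and let $\mathcal U$ be the union of the two candidate sets. It contains both means. Adding the two instances of~\eqref{eq:keybits} gives $\Delta/2\le(1+12L^{1/3}k^{2/3})\osc_{\mathcal U}f$. The best and worst points of $\mathcal U$ prove Corollary~\ref{cor:range}.\qedhere
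\end{enumerate}
\end{proof}

\section{Hardness Results}\label{sec:hard}

We use two average-case conjectures. Each asserts that, for every fixed $\eps\in(0,1/8)$, no randomized polynomial-time test is correct with probability $2/3$ under both of two distributions, for all large sizes.

\smallskip\noindent\textbf{Planted clique}~\cite{Jer,Kuc}. The null distribution is $G(n,1/2)$. The planted distribution adds a clique on a random set of $\lceil n^{1/2-\eps}\rceil$ vertices.

\smallskip\noindent\textbf{Planted sparse vector.} Let $n=\lceil p^{1-\eps}\rceil$ and $\theta=p^{-1/2+2\eps}$. Under the null, $Y\in\R^{p\times n}$ has independent $\mathcal N(0,1/p)$ entries. In the planted case, each entry of the first column is instead $\mathcal N(0,1/(\theta p))$ with probability $\theta$ and zero otherwise. The matrix is then multiplied on the right by a uniformly random orthogonal matrix. This is the detection problem of Mao and Wein~\cite{MW} in the regime $n\theta\gg\sqrt p$, where they prove that low-degree methods fail.

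\begin{theorem}[Polynomial lower bounds]\label{thm:hard}
Fix $\eps>0$, and consider instances of~\eqref{eq:qp} with $m=O(d)$. No randomized polynomial-time algorithm returns
\begin{enumerate}
\item a $d^{3/8-\eps}$-approximation, if the planted clique conjecture holds;
\item a $d^{1/2-\eps}$-approximation, if the planted sparse vector conjecture holds.
\end{enumerate}
\end{theorem}
\begin{proof}See Appendix~\ref{app:hard}.\end{proof}

The second part is a direct translation of the $\ell^1/\ell^2$ formulation of~\cite{QSW}, and we include it for calibration. The first part uses an indefinite objective, together with constraints modeled on the Dantzig selector~\cite{CT}.

\section{Connections and Discussion}\label{sec:disc}

Ellipsoid-based methods fix an inner approximation of $P$ before looking at $f$. Here the relaxation chooses the ellipsoid $\Sigma$ according to $f$, and the rows supply feasible points that can lie far outside it. The explicit inequalities are used twice: we enumerate them, and we control a sign vector against all of them. When $\log m$ is of order $k$, our factor becomes linear in $k$, as the oracle bound would suggest.

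The main open problem is to locate the true exponent in $[1/2,2/3]$. Our two estimates meet when $\alpha_j$ is about $(j/L)^{1/3}$. In that regime, Proposition~\ref{prop:row} bounds the LP step using only an ellipsoid inside $P-P$. A better bound may come from further alternating steps or from higher moments. It would also be interesting to allow semidefinite constraints, where there are infinitely many rows to try.

\appendices

\section{Technical Tools and Preliminaries}

\begin{lemma}[Variance is bounded by width]\label{lem:width}
If $(\mu,\Sigma)$ is feasible for~\eqref{eq:sdp}, then $w(u)\ge2\norm{\Sigma^{1/2}u}$ for all $u\in\R^d$.
\end{lemma}
\begin{proof}
Let $\beta_+$ and $\beta_-$ be the maximum and minimum of $u^\top x$ on $P$. By LP duality there are $\gamma,\gamma'\in\R^m_{\ge0}$ with
\[
\sum_i\gamma_ia_i=u,\qquad \sum_i\gamma_ib_i=\beta_+,\qquad
\sum_i\gamma'_ia_i=-u,\qquad \sum_i\gamma'_ib_i=-\beta_- .
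\]
Therefore
\[
0\le\sum_{i,j}\gamma_i\gamma'_jM_{ij}=(\beta_+-u^\top\mu)(u^\top\mu-\beta_-)-u^\top\Sigma u .
\]
The two factors in the product sum to $w(u)$, so the product is at most $w(u)^2/4$.
\end{proof}

The next lemma is the standard hyperbolic cosine argument; see~\cite{AS}.

\begin{lemma}[Balancing signs]\label{lem:signs}
Given $u_1,\dots,u_m\in\R^j$ of norm at most $\alpha>0$, a greedy procedure finds $\sigma\in\{\pm1\}^j$ with $\max_i|u_i^\top\sigma|\le\alpha\sqrt L$.
\end{lemma}
\begin{proof}
Let $\beta=\sqrt L/\alpha$ and $\Phi(\sigma)=\sum_i\cosh(\beta u_i^\top\sigma)$. For uniform signs, the expectation of $\Phi$ given $\sigma_1,\dots,\sigma_t$ is
\[
\sum_i\cosh\Bigl(\beta\sum_{l\le t}u_i(l)\sigma_l\Bigr)\prod_{l>t}\cosh\bigl(\beta u_i(l)\bigr).
\]
At $t=0$ this is at most $me^{L/2}$. Choose the signs one at a time so that it never increases. At the end, $e^{\beta|u_i^\top\sigma|}\le2me^{L/2}=e^{L}$ for every $i$.
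\end{proof}

We also use two known facts about a $p\times n$ matrix $\Gamma$ with independent standard Gaussian entries, where $p>n$. Both are recorded in~\cite[Appendix~A]{QSW}.
\begin{itemize}
\item[(G1)] With probability at least $1-2e^{-t^2/2}$, all singular values of $\Gamma$ are within $\sqrt n+t$ of $\sqrt p$.
\item[(G2)] If $p\ge Cn$, then with probability at least $1-2e^{-c_1p}$ we have $\norm{\Gamma q}_1\ge\frac p2\norm q$ for all $q$.
\end{itemize}

\section{Good Initialization}\label{app:init}

\begin{proof}[Proof of Proposition~\ref{prop:row}]
For all $i,l\in[m]$,
\[
s_l(x^i)=\bar s_l+a_l^\top\Sigma a_i/\bar s_i=M_{il}/\bar s_i\ge0,
\]
so $x^i\in P$. Choose $i$ attaining the maximum in $\alpha_j$. Since $x^i-\mu=-\Sigma^{1/2}z_i$, Lemma~\ref{lem:width} gives
\[
g(x^i)\ \ge\ 2\norm{\Sigma^{1/2}Q\Sigma^{1/2}z_i}=2\norm{Sz_i}\ \ge\ 2\norm{V_j^\top Sz_i}.
\]
Finally, $V_j^\top S=\operatorname{diag}(\lambda_1,\dots,\lambda_j)V_j^\top$, so the right side is at least $2\lambda_j\alpha_j$.
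\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sign}]
Lemma~\ref{lem:signs}, applied to the vectors $V_j^\top z_i$, gives $\tau\le\alpha_j\sqrt L$. Also $\tau>0$, because the $z_i$ span $\R^d$. Let $h=\tilde x^j-\mu$. Then
\[
|a_i^\top h|=\bar s_i\,|z_i^\top V_j\sigma|/\tau\le\bar s_i
\]
for all $i$, so both $\mu+h$ and $\mu-h$ lie in $P$. Using these two points in the definition of the width,
\[
g(\tilde x^j)\ \ge\ 2h^\top Qh=\frac{2\,\sigma^\top V_j^\top SV_j\sigma}{\tau^2}
=\frac2{\tau^2}\sum_{l\le j}\lambda_l\ \ge\ \frac{2j\lambda_j}{L\alpha_j^2}.\qedhere
\]
\end{proof}

\section{Rounding by Linear Programming}\label{app:round}

\begin{proof}[Proof of Proposition~\ref{prop:round}]
The midpoints lie in $P$ by convexity. For any $x,x',y,y'$, expanding $f$ gives
\begin{equation}\label{eq:polar}
f\Bigl(\frac{x+y}2\Bigr)-f\Bigl(\frac{x+y'}2\Bigr)+f\Bigl(\frac{x'+y'}2\Bigr)-f\Bigl(\frac{x'+y}2\Bigr)
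=\frac12(x-x')^\top Q(y-y').
\end{equation}
Take $x'=\mu$, and let $y,y'$ be the two LP solutions. The right side equals $g(x)/2$, and the left side is at most $2\osc_{\mathcal C}f$.
\end{proof}

\section{Bounding the Bit Complexity}\label{app:bits}

This appendix justifies~\eqref{eq:keybits}. Call a positive number \emph{moderate} if the absolute value of its logarithm is polynomially bounded in the input length.

If $f$ is constant, any point of $P$ will do. Otherwise $f$ has a nonzero rational coefficient, and $P$ contains a ball of moderate radius. So we can compute a moderate $\delta\le\Delta$.

In the variables $(\mu,X)$, the feasible set of~\eqref{eq:sdp} lies in a ball of moderate radius, by Lemma~\ref{lem:width}. It also contains such a ball, centered at $(\mu_0,\mu_0\mu_0^\top+\delta_0I)$. Here $\mu_0$ is a rational interior point of $P$ of polynomial bit length, and $\delta_0$ is a small enough moderate number. The ellipsoid method~\cite{GLS}, followed by slight mixing with this center, gives a rational interior pair with $v(\mu,\Sigma)\ge v^\star-\delta/8$.

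The row initializations, the linear programs and the midpoints are then computed exactly. Only the sign initializations need approximation. For them, use an eigendecomposition of a matrix within $\delta'$ of $S$, and discard its eigenvalues below $\delta/(16d)$. For $\delta'\le\delta/(16d)$, the remaining eigenvalues sum to at least $\tr S-\delta/8$.

Evaluate the potential of Lemma~\ref{lem:signs} and the direction $h_0=\Sigma^{1/2}V_j\sigma$ to precision $\delta'$. Then compute $\tau=\max_i|a_i^\top h_0|/\bar s_i$ exactly for the rounded $h_0$, so that feasibility is exact. The remaining $\lambda_j$, the $\alpha_j$, the $\norm{z_i}$ and the eigenvalues of $\Sigma$ are all moderate. Hence, for a small enough moderate $\delta'$, the bounds of Propositions~\ref{prop:row} and~\ref{prop:sign} lose at most a factor $2$. The derivation of~\eqref{eq:key} then gives~\eqref{eq:keybits}.

\section{Polynomials of Higher Degree}\label{app:poly}

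We first show that a similar family of initializations captures the width of $P$ in all directions at once.

\begin{lemma}\label{lem:list}
In randomized polynomial time, with probability at least $2/3$, one can find $\mu\in P$ and a set $\mathcal X\subset P$ of at most $m+64d$ points such that
\[
w(u)\le\kappa\max_{x\in\mathcal X}|u^\top(x-\mu)|\quad\text{for all }u\in\R^d,\qquad \kappa=Cd^{3/4}L^{1/4}.
\]
\end{lemma}
\begin{proof}
Set $\vartheta=1/(d+1)$ and $d'=5(d+1)$. For $A\succ0$ and any vector $h$,
\begin{equation}\label{eq:det}
\det\bigl[(1-\vartheta)(A+\vartheta hh^\top)\bigr]\le2\det A\quad\Longrightarrow\quad h^\top A^{-1}h\le d'.
\end{equation}
Indeed, the determinant on the left is at least $e^{-1}(1+\vartheta h^\top A^{-1}h)\det A$.

\emph{Choice of the pair.} The function $\log\det(X-\mu\mu^\top)$ is concave. So we can find an interior pair whose $\det\Sigma$ is at least half the maximum over the feasible set of~\eqref{eq:sdp}. Mix this pair with a point mass at $x\in P$, with weight $\vartheta$. The result is feasible and has covariance $(1-\vartheta)(\Sigma+\vartheta hh^\top)$, where $h=x-\mu$. By~\eqref{eq:det}, $\norm{\Sigma^{-1/2}(x-\mu)}^2\le d'$. Consequently
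\begin{equation}\label{eq:outer}
w(u)\le2\sqrt{d'}\,\norm{\Sigma^{1/2}u}.
\end{equation}

\emph{Choice of the points.} Let $T=64d$, $L'=2\ln(20mT)$ and $\nu=(d'L')^{-1/2}$. Since $m>d$, we have $L'=O(L)$. Choose a probability vector $\omega$ that maximizes, up to a factor $2$, the determinant of
\[
A=\nu I+\sum_i\omega_iz_iz_i^\top .
\]
Replacing $\omega$ by $(1-\vartheta)\omega+\vartheta e_i$ gives a matrix that dominates $(1-\vartheta)(A+\vartheta z_iz_i^\top)$. So~\eqref{eq:det} yields $z_i^\top A^{-1}z_i\le d'$ for every $i$.

Draw independent standard Gaussian vectors $\xi_1,\dots,\xi_T\in\R^d$. Let $\mathcal X$ consist of the row initializations and the points
\[
\mu+\Sigma^{1/2}A^{-1/2}\xi_l/\sqrt{d'L'},\qquad l\in[T].
\]
By a union bound, these points all lie in $P$ except with probability $2mTe^{-L'/2}=1/10$. By (G1) with $t=3\sqrt d$, except with probability $2e^{-9/2}$ we also have $\max_l|\xi_l^\top q|\ge\norm q/2$ for all $q$. Assume that both events hold.

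\emph{Covering a direction.} Fix $u\ne0$ and put $y=\Sigma^{1/2}u$. The rows give $|u^\top(x^i-\mu)|=|z_i^\top y|$. Suppose that all these values are below $\sqrt\nu\norm y$. Then $y^\top Ay\le2\nu\norm y^2$, and Cauchy--Schwarz gives $y^\top A^{-1}y\ge\norm y^2/(2\nu)$. So one of the Gaussian points $x$ has
\[
|u^\top(x-\mu)|\ge\frac{\norm{A^{-1/2}y}}{2\sqrt{d'L'}}\ge\frac{\norm y}{\sqrt{8\nu d'L'}}=\sqrt{\nu/8}\,\norm y .
\]
In either case the maximum over $\mathcal X$ is at least $\sqrt{\nu/8}\,\norm y$. Combining this with~\eqref{eq:outer} proves the lemma. Halving the Gaussian steps leaves room to round them to rationals, at the cost of a constant factor.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Take $\mu$ and $\mathcal X$ from Lemma~\ref{lem:list}, and write
\[
f(\mu+h)=f(\mu)+\sum_{j=1}^DF_j(h,\dots,h)
\]
with symmetric $j$-linear forms $F_j$. Let $R_j$ be the maximum of $|F_j|$ on $(P-P)^j$. Then $\Delta\le2\sum_jR_j$. Put $\rho_0=C_1\kappa^{D-2}d^{2/3}L^{1/3}$, with $C_1$ large.

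\emph{Large multilinear values.} For each $j$ we find $x_1,\dots,x_j\in P$ with
\begin{equation}\label{eq:multi}
|F_j(x_1-\mu,\dots,x_j-\mu)|\ge R_j/\rho_0 .
\end{equation}
For $j=1$, two linear programs suffice. For $j\ge2$, start from a maximizing tuple and apply Lemma~\ref{lem:list} to its first $j-2$ arguments in turn. This gives $x_1,\dots,x_{j-2}\in\mathcal X$ for which the bilinear form
\[
B=F_j(x_1-\mu,\dots,x_{j-2}-\mu,\cdot\,,\cdot)
\]
has maximum at least $R_j/\kappa^{j-2}$ on $(P-P)^2$. By~\eqref{eq:polar}, the quadratic function $B(x-\mu,x-\mu)$ has range at least $R_j/(4\kappa^{j-2})$ on $P$. Apply Corollary~\ref{cor:range} to it. One of the two returned points satisfies~\eqref{eq:multi} when used as both $x_{j-1}$ and $x_j$. The algorithm tries all tuples from $\mathcal X$ and keeps the best.

\emph{Returning to $f$.} Consider the polynomial
\[
\phi(t)=f\Bigl(\mu+\sum_{l\le j}t_l(x_l-\mu)\Bigr)
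\]
on the grid $\{t\in\frac1D\mathbb Z_{\ge0}^j:\sum_lt_l\le1\}$. Every grid point corresponds to a point of $P$. The coefficient of $t_1\cdots t_j$ in $\phi$ is $j!\,F_j(x_1-\mu,\dots,x_j-\mu)$.

A polynomial of degree at most $D$ is determined by its values on this grid. So the coefficient is a linear combination of the grid values, with weights that depend only on $j$ and $D$. The weights sum to zero, because the coefficient vanishes for a constant polynomial. Hence the oscillation of $\phi$ on the grid is at least $R_j/(C'_D\rho_0)$, where $C'_D$ depends only on $D$.

Return the best grid point over all $j$. Its value exceeds $f_{\min}$ by at least $\Delta/(2DC'_D\rho_0)$. Substituting the value of $\kappa$ gives the stated factor.
\end{proof}

\section{Proofs of the Hardness Results}\label{app:hard}

We may assume that $\eps<1/8$. A randomized algorithm can be repeated and its best feasible output kept, so its failure probability is negligible.

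\begin{proof}[Proof of Theorem~\ref{thm:hard}, part 1]
Given a graph on $[n]$, let $A_{ij}=1$ for edges and on the diagonal, and $A_{ij}=-1$ otherwise. Put $t=\lceil n^{1/2-\eps}\rceil$ and $\eta=\lceil2\sqrt{t\ln n}\rceil$. The instance is
\[
f(x)=x^\top Ax,\qquad
P=\Bigl\{x\in[0,1]^n:\ \sum_ix_i\le t,\ \ \norm{Ax-tx}_\infty\le\eta\Bigr\}.
\]
It has $d=n$ and $m=4n+1$, and $0\in P$. Every $x\in P$ satisfies
\begin{equation}\label{eq:dantzig}
t\norm x^2=f(x)-x^\top(Ax-tx)\le f(x)+\eta t .
\end{equation}

\emph{The noise.} Let $U$ be the planted clique, with $U=\emptyset$ under the null. Put $W=A-\mathbf 1_U\mathbf 1_U^\top$. Given $U$, the entries of $W$ above the diagonal are independent, centered and bounded by $1$.

For nonempty $I,J\subseteq[n]$, the off-diagonal part of $\mathbf 1_I^\top W\mathbf 1_J$ is a combination of these entries whose squared coefficients sum to at most $2|I||J|$. By Hoeffding's inequality, its square exceeds $12|I||J|(|I|+|J|)\ln n$ with probability at most $2n^{-3(|I|+|J|)}$. The diagonal contributes at most $|I\cap J|$. By a union bound, with probability $1-o(1)$,
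\[
|\mathbf 1_I^\top W\mathbf 1_J|\le C\sqrt{\ln n}\,\bigl(|I|\sqrt{|J|}+\sqrt{|I|}\,|J|\bigr)\qquad\text{for all }I,J.
\]
Write a vector $x\ge0$ as $\int_0^\infty\mathbf 1_{I(u)}\,du$, where $I(u)=\{i:x_i>u\}$. Then $\int|I(u)|\,du=\norm x_1$. With the coordinates sorted in decreasing order, we also have
\[
\int\sqrt{|I(u)|}\,du=\sum_jx_{(j)}\bigl(\sqrt j-\sqrt{j-1}\bigr)\le\norm x\sqrt{1+\ln n}.
\]
Integrating the bound over both level sets gives
\begin{equation}\label{eq:noise}
|x^\top Wx|\le C_1t\norm x\ln n\qquad\text{for all }x\in P.
\end{equation}
Define the threshold $\beta=2C_1t\sqrt\eta\ln n=O\bigl((t\ln n)^{5/4}\bigr)$.

\emph{Null case.} Here $f(x)=x^\top Wx$. Together, \eqref{eq:dantzig} and~\eqref{eq:noise} give $\norm x^2\le C_1\norm x\ln n+\eta$. For large $n$ this forces $\norm x\le2\sqrt\eta$. Therefore $f_{\max}\le\beta$.

\emph{Planted case.} For $i\in U$ we have $(A\mathbf 1_U)_i=t$. For $i\notin U$ this entry is a sum of $t$ independent signs, so its absolute value exceeds $\eta$ with probability at most $2n^{-2}$. With probability $1-o(1)$, then, $\mathbf 1_U\in P$ and $f_{\max}\ge t^2$.

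We also need to bound $f_{\min}$. If $x\in P$ and $f(x)\le0$, then~\eqref{eq:dantzig} gives $\norm x\le\sqrt\eta$. It follows from~\eqref{eq:noise} that
\[
f(x)=(\mathbf 1_U^\top x)^2+x^\top Wx\ge-\beta.
\]
So $f_{\min}\ge-\beta$, and every $\rho$-approximation has value at least $t^2/\rho-\beta$.

For $\rho=n^{3/8-\eps}$, the ratio $t^2/(\rho\beta)$ is $\Omega(n^{\eps/4}/\ln^{5/4}n)$, which tends to infinity. Testing whether $f(\hat x)>\beta$ therefore distinguishes the two distributions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}, part 2]
Round the entries of $Y$ to precision $p^{-10}$. The instance is
\[
f(q,u)=\norm{Yq}^2,\qquad
P=\Bigl\{(q,u)\in\R^n\times\R^p:\ -u\le Yq\le u,\ \ \sum_iu_i\le1,\ \ \norm q_\infty\le3\Bigr\}.
\]
It has $d\le2p$, $m=O(d)$ and $f_{\min}=0$. The estimates below hold with probability $1-o(1)$, and the rounding affects them negligibly.

Under the null, (G1) and (G2) give $\norm{Yq}\le2\norm q$ and $\norm{Yq}_1\ge\sqrt p\,\norm q/3$ for all $q$. Hence $f_{\max}\le36/p$.

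In the planted case, the planted column has norm at least $1/2$ and at most $2\theta p$ nonzero entries. Up to rounding, it equals $Yq_0$ for a unit vector $q_0$. The point $q=q_0/\norm{Yq_0}_1$, $u=|Yq|$ is feasible and shows that $f_{\max}\ge1/(3\theta p)$.

A $d^{1/2-3\eps}$-approximation thus has value $\Omega(p^{-1+\eps})$ in the planted case. This exceeds $36/p$ for large $p$, so it distinguishes the two distributions. Since $\eps$ is arbitrary, the claim follows.
\end{proof}

\end{document}
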